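# Integral Fourier coefficients for quaternionic cusp forms on U(2,n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hilado, McGlade and Yan showed that certain theta lifts from U(1,1) are quaternionic cusp forms on U(2,n) with algebraic Fourier coefficients. We prove that for $\ell\ge\max(n+1,\lfloor 3n/2\rfloor)$ the whole space of quaternionic cusp forms of weight $\ell$, at any level, has a basis whose Fourier coefficients are cyclotomic numbers with bounded denominators. For every $\ell\ge n+1$ the same holds for a subspace that contains all tempered forms and all the earlier lifts.

## 1. Introduction

Let $E\subset\mathbb C$ be an imaginary quadratic field, $V$ a hermitian space over $E$ of signature $(2,n)$ with $n\ge1$, and $G=\mathrm U(V)$. Write $V=Eb\oplus V_0\oplus Eb^*$, where $b,b^*$ are isotropic, orthogonal to $V_0$, and $(b,b^*)=1$.

For a compact open $K\subset G(\mathbb A_f)$, let $S_\ell(K)$ be the space of quaternionic cusp forms of weight $\ell$ and level $K$. By [HMY], each $F\in S_\ell(K)$ has scalar Fourier coefficients $a_F(T,g)$, where $T\in V_0$, $(T,T)>0$ and $g\in G(\mathbb A_f)$.

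### Previous results

- Hilado, McGlade and Yan [HMY, Theorem 1.4] treat $\ell>n+1$. They show that a suitable holomorphic cusp form on U(1,1) with coefficients in $L\subset\overline{\mathbb Q}$ has a non-zero quaternionic lift with coefficients in $L(\mu_\infty)$. These lifts are endoscopic, and non-tempered if $n\ge2$.
- Kim and Shan [KS] prove rationality, with bounded denominators, for a family of Eisenstein series on U(2,n) with $n\equiv2\pmod 4$.
- Pollack proves that the whole cuspidal space has a basis with algebraic coefficients for $G_2$ in even weight at least 6 [P1], and for $F_4,E_6,E_7,E_8$ [P2]. These results do not cover unitary groups.

To our knowledge, algebraicity was not known for general quaternionic cusp forms on U(2,n).

### New results

Call $F$ **arithmetic** if for every $g\in G(\mathbb A_f)$ there are integers $D,m\ge1$ such that
$$D\,a_F(T,g)\in\mathbb Z[e^{2\pi i/m}]\quad\text{for all }T.$$
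Throughout, $\ell\ge n+1$ and $\kappa=2\ell+2-n$.

**Theorem A.** *Suppose $\ell\ge\max(n+1,\lfloor 3n/2\rfloor)$. For every $E$, $V$ and $K$, the space $S_\ell(K)$ has a basis of arithmetic forms. It is spanned by theta lifts of holomorphic cusp forms of scalar weight $\kappa$ on unitary groups of signature $(1,\ell+1)$.*

To state the more precise result, let $\pi$ be a cuspidal representation contributing to $S_\ell(K)$. Then $\pi_\infty$ is a discrete series representation with infinitesimal character
$$\Big\{\ell-\tfrac{n-1}2\Big\}\cup\Big\{\tfrac{n-1}2,\tfrac{n-3}2,\dots,-\tfrac{n-1}2\Big\}\cup\Big\{-\ell+\tfrac{n-1}2\Big\}.\tag{1}$$
Extend $\pi$ to the similitude group [LS] and apply cohomological base change [Sn, Theorem A.1]. This gives an isobaric representation
$$BC(\pi)=\boxplus_i\,\tau_i[d_i]$$
that matches $\pi$ at almost all primes and has infinitesimal character (1). Here $\tau_i$ is a conjugate self-dual cuspidal representation of $\mathrm{GL}_{n_i}(\mathbb A_E)$, and $\tau[d]=\tau|\cdot|^{(d-1)/2}\boxplus\dots\boxplus\tau|\cdot|^{(1-d)/2}$.

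**Theorem B.** *For every $\ell\ge n+1$ there is a Hecke-stable subspace $S^\theta_\ell(K)\subset S_\ell(K)$, spanned by lifts as in Theorem A, with the following properties.*

1. *It has a basis of arithmetic forms.*
2. *It contains the $\pi$-isotypic part of $S_\ell(K)$ whenever*
$$\sum_{i:\ d_i>\ell-n}n_i\le1.\tag{$*$}$$

Condition $(*)$ holds for tempered $\pi$, where all $d_i=1$. It also holds for the lifts of [HMY], where the only block that can have $d_i>1$ is $\tau[n]$ with $\tau$ a character.

*Theorem B implies Theorem A.* A block with $d_i\ge2$ contributes to (1) $n_i$ progressions of length $d_i$ and difference 1. They lie in the middle part of (1), because the outer entries are at distance $\ell-n+1\ge2$ from it. Hence
$$(\ell-n+1)\sum_{d_i>\ell-n}n_i\le n.$$
If $\ell\ge\lfloor3n/2\rfloor$, then $2(\ell-n+1)>n$, and $(*)$ follows. ∎

**Corollary C.** *Each simultaneous eigenspace in $S_\ell^\theta(K)$ of the $\mathbb Q$-valued unramified Hecke algebra has a basis with coefficients in $L(\mu_\infty)$, where $L\subset\overline{\mathbb Q}$ is generated by the eigenvalues.*

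We do not treat weights $\ell\le n$, or the non-tempered representations that violate $(*)$. We also do not claim that a form is determined by its coefficients $a_F$.

### Method

Sections 3 and 4 construct the lift and prove B(2). The main new ingredient is Theorem 7.1. It expresses each Fourier coefficient of a lift through Serre duality pairings, on CM abelian varieties, between Fourier–Jacobi coefficients and indefinite theta classes. These pairings are integral and Galois-equivariant uniformly in $T$, which gives B(1).

The plan of spanning by theta lifts follows [P1]. The unfolding extends that of [HMY], and the Fock-model identities are in the style of Kudla and Millson.

## 2. Preliminaries

Groups act on the left, and forms are linear in the first variable. Let $\psi$ be the character of $\mathbb Q\backslash\mathbb A$ with $\psi_\infty(x)=e^{2\pi ix}$. Write $[R]=R(\mathbb Q)\backslash R(\mathbb A)$, and let $E^1$ be the norm-one torus. For a character $\lambda$ of $[E^1]$, put $\tilde\lambda(z)=\lambda(z/\bar z)$.

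### 2.1. Quaternionic forms

Decompose $V_{\mathbb R}=V^+\oplus V^-$, with orthogonal bases $u_1,u_2$ and $v_1,\dots,v_n$ of norms $1$ and $-1$. Put
$$K_\infty=\mathrm U(V^+)\times\mathrm U(V^-),\qquad \mathbb V_\ell=\mathrm{Sym}^{2\ell}V^+\otimes{\det}_{V^+}^{-\ell}.$$
Since $\mathbb V_\ell$ is self-dual, we view a $\mathbb V_\ell$-valued form as a $K_\infty$-equivariant map $P\mapsto F_P$ to scalar functions.

As an $\mathrm{SU}(V^+)$-module, $\mathfrak p=\mathbb C^2\otimes\mathbb C^{2n}$. The Schmid equations of [HMY] say that $X\otimes P\mapsto XF_P$ kills the $\mathrm{Sym}^{2\ell-1}$-isotypic part of $\mathfrak p\otimes\mathbb V_\ell$. In terms of the matrix units $X^+_{i\beta}:v_\beta\mapsto u_i$ and $X^-_{i\beta}:u_i\mapsto v_\beta$, they read
$$X^+_{1\beta}F_{u_2Q}=X^+_{2\beta}F_{u_1Q},\qquad \sum_iX^-_{i\beta}F_{u_iQ}=0\qquad(Q\in\mathrm{Sym}^{2\ell-1}V^+).\tag{2}$$
The minimal $K_\infty$-type of the quaternionic discrete series $\Pi_\ell$ satisfies these relations [GW].

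**Lemma 2.1.** *Let $\mathcal M$ be the $(\mathfrak g,K_\infty)$-module generated by $\mathbb V_\ell$ subject to (2). Then $\mathbb V_\ell$ occurs once in $\mathcal M$. Hence $\mathcal M$ has an infinitesimal character, and $\Pi_\ell$ is its only irreducible quotient.*

*Proof.* The $j$-th graded piece of $\mathcal M$ is a quotient of $\mathrm{Sym}^j\mathfrak p\otimes\mathbb V_\ell$. By (2), a functional on it is a tensor in which each $\mathbb C^2$-index of $\mathfrak p$ can be exchanged with any index of $\mathbb V_\ell$. The tensor is therefore symmetric in all $2\ell+j$ such indices. So this piece is $\mathrm{Sym}^{2\ell+j}$-isotypic. ∎

Thus $S_\ell(K)$ is finite-dimensional. It equals $\bigoplus\pi_f^K$, summed with multiplicity over cuspidal $\pi$ with $\pi_\infty=\Pi_\ell$.

The stabiliser of $Eb$ has Levi elements $m_G(z,g_0)=\mathrm{diag}(z,g_0,\bar z^{-1})$. Its unipotent radical $N_G$ consists of the maps
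$$n(x,\zeta):\quad b\mapsto b,\quad v\mapsto v-(v,x)b,\quad b^*\mapsto b^*+x+\big(\zeta-\tfrac12(x,x)\big)b,$$
with $x\in V_0$ and $\bar\zeta=-\zeta$. Put $\psi_T(n(x,\zeta))=\psi(\operatorname{tr}_{E/\mathbb Q}(T,x))$.

Let $\mathcal W_T$ be the Whittaker function that [HMY, Theorem 1.1] attaches to the character $\psi_{T,\infty}$. We have only relabelled their characters. That theorem gives, for every quaternionic modular form $F$,
$$\int_{[N_G]}F(ug_fg_\infty)\overline{\psi_T(u)}\,du=a_F(T,g_f)\mathcal W_T(g_\infty),\tag{3}$$
and its explicit formula gives
$$\mathcal W_T(m_G(z,g_0)g)=|z|^{2\ell+2}\,\mathcal W_{zg_0^{-1}T}(g).\tag{4}$$

### 2.2. Weil representations

For a skew-hermitian space $(U,\langle\,,\rangle)$, signature and positivity refer to the hermitian form $\{x,y\}=i\langle x,y\rangle$. Write $U(t)$ for $U$ with its form multiplied by $t\in\mathbb Q$. The Heisenberg group $\mathcal H(U)=U\times\mathbb Q$ has the law
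$$(x,r)(x',r')=(x+x',\,r+r'+\operatorname{Re}\langle x,x'\rangle).$$
For non-degenerate $U$, let $\rho_U$ be its smooth adelic Schrödinger representation with central character $\psi$, and let $\theta$ be the theta functional.

Fix a Hecke character $\chi$ of $E$ that extends the quadratic character of $E/\mathbb Q$ and has $\chi_\infty(z)=\bar z/|z|$. It determines a Weil representation $\omega_U$ of $\mathrm U(U)(\mathbb A)$, and $\theta$ is invariant under rational points [GR, Ku].

For an isotropic $E$-subspace $Y$, evaluation at $0$ in the mixed model is an $\mathcal H(Y^\perp)$-equivariant map $\mathrm{ev}_Y:\rho_U\to\rho_{Y^\perp/Y}$. If $p$ stabilises $Y$ and $d=\det(p|_Y)$, then
$$\mathrm{ev}_Y\circ\omega_U(p)=\chi(d)\,|d|_{\mathbb A_E}^{1/2}\;\omega_{Y^\perp/Y}(p)\circ\mathrm{ev}_Y.\tag{5}$$

At infinity we use the Fock model. Take an orthogonal basis $x_p$ of $U_{\mathbb R}$ with norms $\pm1$. The model consists of polynomials in variables $z_p$ for positive $x_p$ and $z'_p$ for negative $x_p$. Put
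$$(A_p,B_p)=(z_p,\partial_{z_p})\qquad\text{or}\qquad(A_p,B_p)=(-\partial_{z'_p},z'_p)$$
respectively. The antiholomorphic Heisenberg derivative in the direction $x_p$ is a non-zero multiple of $B_p$. The matrix unit $x_q\mapsto x_p$ acts by $A_pB_q$. Thus the maximal compact subgroup acts on the vacuum vector by ${\det}_{U^-}^{-1}$, as (5) and our choice of $\chi_\infty$ require.

### 2.3. Holomorphic forms on U(1,ℓ+1)

Let $W$ be skew-hermitian of signature $(1,\ell+1)$, and let $H=\mathrm U(W)$. Write $W=Ee\oplus W_0\oplus Ee^*$, where $e,e^*$ are isotropic, orthogonal to $W_0$, and $\langle e^*,e\rangle=1$. Then $W_0$ is negative definite of dimension $\ell$.

Put $w_0=(ie+e^*)/\sqrt2$ and complete it to an orthogonal basis by vectors $w_1,\dots,w_{\ell+1}$ of norm $-1$. Let $K'_\infty$ be the stabiliser of $W^+=\mathbb Cw_0$.

Let $\mathcal S_\kappa(W)$ be the space of cusp forms $f(h_\infty h_f)=\mathbf f(h_\infty w_0,h_f)$ on $[H]$, where $\mathbf f$ is holomorphic on the positive cone and homogeneous of degree $-\kappa$.

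The stabiliser $P_H$ of $Ee$ has Levi elements $m_H(a,k)=\mathrm{diag}(a,k,\bar a^{-1})$. Its unipotent radical $N_H\cong\mathcal H(W_0(-1))$ consists of the maps
$$u(y,r):\quad e\mapsto e,\quad y'\mapsto y'+\langle y',y\rangle e,\quad e^*\mapsto e^*+y+\big(r+\tfrac12\langle y,y\rangle\big)e.$$

## 3. The lift

Let $\mu=(\mu_1,\mu_2)$ be characters of $[E^1]$ with $\mu_{1,\infty}(z)=z$ and $\mu_{2,\infty}(z)=z^2$. Put
$$\omega(g,h)=\omega_\mu(g,h)=\mu_1(\det g)\,\mu_2(\det h)\,\omega_{V\otimes W}(g\otimes h),\qquad \nu=\chi^{\ell+2}\tilde\mu_1.$$

Attach the Fock variables $z_i,\ z_{\beta j},\ z'_{ij},\ z'_\beta$ to $u_i\otimes w_0,\ v_\beta\otimes w_j,\ u_i\otimes w_j,\ v_\beta\otimes w_0$, where $j\ge1$. The vacuum transforms under $K_\infty\times K'_\infty$ by ${\det}_{V^+}^{-\ell}\,{\det}_{W^+}^{2-n}$. Hence the vectors
$$\varphi_P=P(z_1,z_2)\qquad(P\in\mathbb V_\ell)$$
span a copy of $\mathbb V_\ell\boxtimes{\det}_{W^+}^{\kappa}$.

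For $f\in\mathcal S_\kappa(W)$, $F\in S_\ell(K)$ and $\phi$ in the finite part $\omega_f$, define $\theta_\mu(f,\phi)$ and $\theta^*(F,\phi)$ by
$$\theta_\mu(f,\phi)_P(g)=\int_{[H]}\theta\big(\omega(g,h)(\varphi_P\otimes\phi)\big)f(h)\,dh,$$
$$\langle P,P'\rangle\,\theta^*(F,\phi)(h)=\int_{[G]}\theta\big(\omega(g,h)(\varphi_P\otimes\phi)\big)\overline{F_{P'}(g)}\,dg.$$
The second definition makes sense by Schur's lemma.

We use Rallis's constant term formula [Ra, Wu]. For an isotropic subspace $I\subset V$, the constant term of the lift of a cusp form along the stabiliser of $I$ is its lift to $\mathrm U(I^\perp/I)$, with $\mathrm{ev}_{I\otimes W}$ applied to the Schwartz data. The same holds with $V$ and $W$ exchanged.

**Lemma 3.1.** *The lift $\theta_\mu(f,\phi)$ is a quaternionic modular form of weight $\ell$. The complex conjugate of $\theta^*(F,\phi)$ lies in $\mathcal S_\kappa(W)$. Every cuspidal $\pi$ with $\pi_\infty=\Pi_\ell$ lifts to zero on $\mathrm U(W_0)$.*

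*Proof.* Let $Y_j^+:w_j\mapsto w_0$ and $Y_j^-:w_0\mapsto w_j$ be matrix units. Holomorphy of $f$ means $Y_j^+f=0$ for all $j$. In the Fock model,
$$X^+_{i\beta}=z_iz'_\beta-\sum_j\partial_{z'_{ij}}\partial_{z_{\beta j}},\qquad X^-_{i\beta}=\sum_jz_{\beta j}z'_{ij}-\partial_{z'_\beta}\partial_{z_i},$$
$$Y^+_j=\sum_iz_iz'_{ij}-\sum_\beta\partial_{z'_\beta}\partial_{z_{\beta j}},\qquad Y_j^-=\sum_\beta z_{\beta j}z'_\beta-\sum_i\partial_{z'_{ij}}\partial_{z_i}.$$
Therefore
$$X^+_{1\beta}\varphi_{u_2Q}=X^+_{2\beta}\varphi_{u_1Q},\qquad\sum_iX^-_{i\beta}\varphi_{u_iQ}=\sum_jY_j^+\big(z_{\beta j}Q(z_1,z_2)\big).\tag{6}$$
Integration by parts on $[H]$ now gives (2).

In the other direction,
$$Y_j^-z_1^{2\ell}=\sum_\beta X^+_{1\beta}(z_{\beta j}z_1^{2\ell-1}).$$
After integration by parts on $[G]$, a vector of $\mathrm{SU}(V^+)$-type $\mathrm{Sym}^{2\ell-1}$ is paired with a $\mathfrak p$-derivative of $F$. That derivative has type $\mathrm{Sym}^{2\ell+1}$ by (2). So $Y_j^-\theta^*=0$, and $\overline{\theta^*}$ is holomorphic of weight $\kappa$.

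Finally, by (5), $G(\mathbb R)$ acts on the target of $\mathrm{ev}_{V\otimes e}$ through $\omega_{V\otimes W_0}$. There the centre of $\mathrm U(V^+)$ has weights at most $-2\ell$, so $\mathbb V_\ell$ does not occur. The lift to $\mathrm U(W_0)$ therefore vanishes, and $\theta^*$ is cuspidal. ∎

Call $\mu$ **admissible** for $K$ if there is an odd inert prime $p$ such that $\nu$ is ramified at $p$ and $K$ contains the stabiliser $K_p$ of a self-dual lattice in $V_p$.

Define $S_\ell^\theta(K)$ to be the span of the $\theta_\mu(f,\phi)$, over all $W$, all admissible $\mu$, all $f\in\mathcal S_\kappa(W)$ and all $K$-invariant $\phi$. It is stable under the Hecke algebra of $K$.

**Lemma 3.2.** $S_\ell^\theta(K)\subset S_\ell(K)$.

*Proof.* By (5), the constant term along the stabiliser of $I$ transforms on the left under $\mathrm{GL}(I)$ by $\nu(\det)|\det|_{\mathbb A_E}^{(\ell+2)/2}$. It is also right $K_p$-invariant. Since $\nu_p$ is ramified, the Iwasawa decomposition forces it to vanish. ∎

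The next lemma gives the archimedean non-vanishing that we need. The idea of projecting onto a discrete series of the other group comes from [L1].

**Lemma 3.3.** *Identify $\mathbb V_\ell$ with the minimal type of $\Pi_\ell$. The integrals*
$$\int_{G(\mathbb R)}\langle\omega(g)\varphi_P,\varphi_{P'}\rangle\,\overline{\langle\Pi_\ell(g)P,P'\rangle}\,dg\tag{7}$$
*converge absolutely and are not all zero.*

*Proof.* Let $\Psi(g,h)\in\operatorname{End}\mathbb V_\ell$ be the compression of $\omega(g,h)$ to the span of the $\varphi_P$.

Suppose $g$ and $h$ are exponentials of elements in the non-compact parts of the Cartan decompositions. Then $g\otimes h$ is a positive definite matrix. Let $A$ and $D$ be its diagonal blocks on $(V\otimes W)^+$ and $(V\otimes W)^-$. The Harish-Chandra decomposition shows that the compression of $\omega(g,h)$ to $\mathrm{Sym}^{2\ell}(V\otimes W)^+$ is $\det(D)^{-1}\mathrm{Sym}^{2\ell}(A^{-1})$. Hence $\Psi(g,h)$ is positive definite for such $g,h$.

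Put
$$\Xi(g)=\int_{H(\mathbb R)}\Psi(g,h)\,\{hw_0,w_0\}^{-\kappa}\,dh.$$
In the radial coordinate $t$ on $H(\mathbb R)$, matrix coefficients of Fock vectors are $O(e^{-(n+2)t})$, locally uniformly in $g$. The second factor is $O(e^{-\kappa t})$, and the Haar density is $O(e^{(2\ell+2)t})$. Since $n+2+\kappa=2\ell+4$, we may differentiate under the integral and integrate by parts. By (6), $\Xi$ satisfies (2).

The function $\Xi$ is also $K_\infty$-equivariant on both sides. By Lemma 2.1 it is analytic, and its Taylor series at 1 is determined by the scalar $\Xi(1)$. So it is proportional to the compression of $\Pi_\ell(g)$ to $\mathbb V_\ell$.

The integrand defining $\Xi$ is right $K'_\infty$-invariant, and $\{hw_0,w_0\}>0$ for the exponentials $h$ above. Thus $\Xi(g)$ is positive definite for the exponentials $g$ above. It follows that $\operatorname{tr}(\Psi(g,1)\Xi(g)^*)>0$ on all of $G(\mathbb R)$.

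Both factors are square-integrable. For $\Xi$ this holds because $\Pi_\ell$ is a discrete series. For $\Psi$ it holds because $\Psi(g,1)\ll\prod_i(\cosh t_i)^{-\ell-2}$ in radial coordinates and $\ell+2>n+1$. Hence the sum of (7) over an orthonormal basis is positive. ∎

## 4. Proof of Theorem B(2)

Fix $\pi$ satisfying $(*)$, and put $s_0=(\ell-n)/2$. Choose a finite set of places $S_0\ni2,\infty$ outside which:

- $E,V,\chi,\pi$ and the $\tau_i$ are unramified;
- $BC(\pi)$ matches $\pi$;
- $K$ contains the stabiliser of a self-dual lattice.

Fix an inert prime $p\notin S_0$. Given $\mu_1$, let $S$ consist of $S_0$, $p$ and the primes where $\mu_1$ ramifies.

**Lemma 4.1.** *One can choose $\mu_1$ so that $\nu$ is ramified at $p$ and $L^S(s,BC(\pi)^\vee\otimes\nu)$ has no zero at $s=s_0+\frac12$.*

*Proof.* Characters of closed subgroups of $[E^1]$ extend. So we may prescribe $\mu_1$ at infinity and on the units at finitely many primes.

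The block $\tau_i[d_i]$ contributes the factors $L^S(x,\tau_i^\vee\otimes\nu)$ with
$$x=\tfrac12(\ell-n+d_i)-j,\qquad0\le j<d_i.$$
If $d_i\le\ell-n$, then $x\ge1$, and there is no zero [JS]. If this covers all blocks, any $\mu_1$ ramified at $p$ will do.

Otherwise there is exactly one further block $\tau[d]$, and $\tau$ is a character. Write $\eta=\tau^{-1}\nu$ and $\eta_\infty(z)=(z/|z|)^w$. By (1), $\tau_\infty=(z/\bar z)^c$ with $|2c|\le n-d$ and $2c\equiv n-d\pmod2$. Also $\nu_\infty=(z/|z|)^{-\ell}$. Thus
$$w\equiv2x\pmod 2,\qquad x+|w|/2\ge\ell-n+1>0.$$
So the gamma factor of $\eta$ is finite at $x$. By the functional equation, $L(x,\eta)\ne0$ unless $x=\frac12$. Removing Euler factors can create a zero only at $x=0$.

*Case 1: $w$ is even.* All the $x$ are integers. Take $\mu_1$ sufficiently ramified at the primes of $S_0\cup\{p\}$. Then $\eta$ is ramified above every prime of $S$, so $L^S(x,\eta)=L(x,\eta)\neq0$.

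*Case 2: $w$ is odd.* We need only $L(\frac12,\eta)\neq0$. Put $k=-(w+1)/2$. Take a skew-hermitian line $U$ with no self-dual lattice at $p$, positive if $k\ge0$ and negative otherwise. Then $\omega_{U,\infty}$ has a non-zero vector $\xi_\infty$ of weight $z^k$.

Since $\mathcal H(U)(\mathbb Q)\mathcal H(U)(\mathbb A_f)$ is dense in $\mathcal H(U)(\mathbb A)$, we have $\theta(\xi_\infty\otimes\xi_f)\neq0$ for some $\xi_f$. So some character $\lambda$ of $[E^1]$ with $\lambda_\infty=z^k$ occurs in the theta functions of $U$. The Rallis inner product formula for $\mathrm U(1)\times\mathrm U(1)$ [L2, Ya] gives $L(\frac12,\chi\tilde\lambda^{-1})\ne0$.

At $p$, the trivial character occurs for the line that has a self-dual lattice. By theta dichotomy [HKS] it does not occur for $U_p$, so $\lambda_p\neq1$.

The character $\tau\chi^{-\ell-1}\tilde\lambda^{-1}$ is conjugate self-dual with infinity type $z/\bar z$. It is therefore trivial on $\mathbb A^\times$, and equals $\tilde\mu_1$ for some $\mu_1$ with $\mu_{1,\infty}(z)=z$. For this choice, $\eta=\chi\tilde\lambda^{-1}$ and $\nu$ is ramified at $p$. ∎

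Fix this $\mu_1$, and put $\mu=(\mu_1,\mu_1^2)$. It is admissible.

Let $I_v(s)$ be the Siegel degenerate principal series of $\mathrm U(V\oplus V(-1))(\mathbb Q_v)$ attached to $\nu_v$. Let $Z_v(s)$ be the doubling zeta integral of $\pi_v$. Each local space $W_v$ of dimension $\ell+2$ gives a Siegel–Weil submodule $R(W_v)\subset I_v(s_0)$, which is a quotient of $\omega_v\otimes\bar\omega_v$. We use four known results.

**(a)** For finite $v$, some section makes $Z_v(s)$ a non-zero constant [LR]. So the least order of $Z_v$ at $s_0$, over all data, is at most 0. The corresponding Laurent coefficient $Z_v^*$ is a non-zero $G(\mathbb Q_v)\times G(\mathbb Q_v)$-equivariant pairing.

**(b)** For finite $v$, the submodules $R(W_v)$ span $I_v(s_0)$. Each quotient $I_v(s_0)/R(W_v)$ is zero or isomorphic to some $R(W')$ with $\dim W'=2\dim V-\dim W_v<\dim V$ [KuS].

**(c)** In the local theta correspondence, the unitary-group parts of the two supercuspidal supports correspond. The general linear parts agree up to a twist, apart from extra characters on one side. Extra characters on the side of $G$ are unramified twists of $\nu_v$. This is Kudla's theorem [MVW, Chapter 3].

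**(d)** Suppose that $\pi$ lifts to zero on $\mathrm U(W_0)$ and that all its local lifts to $H$ are non-zero. For factorizable data unramified outside $S$, the function
$$\frac{L^S(s+\frac12,BC(\pi)^\vee\otimes\nu)}{b^S(s)}\prod_{v\in S}Z_v(s)\tag{8}$$
is holomorphic at $s_0$. Its value there is a non-zero constant times the inner product of the corresponding lifts. Here $b^S(s_0)$ is a product of Dirichlet $L$-values at integers $\ge2$. This is the Rallis inner product formula. See [GQT, §§1, 11] for $\dim V<\dim W\le2\dim V$, and [L2] for larger $W$.

By (a) and (b), at each finite $v\in S$ the pairing $Z_v^*$ is non-zero on some $R(W_v)$.

At $p$ it is non-zero for *both* choices of $W_p$. Otherwise, by (b), $\pi_p$ would have a non-zero lift to some $\mathrm U(W')$ with $\dim W'<n+2$. The general linear part of the support of $\pi_p$ consists of $\lfloor(n+2)/2\rfloor$ unramified characters. None of them is an extra character in (c), since $\nu_p$ is ramified. So $\dim W'\ge2\lfloor(n+2)/2\rfloor$. This forces $n$ to be odd and the trivial character of $\mathrm U(1)$ to correspond to $\mathrm U(0)$. That means $\nu_p=1$, a contradiction.

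The local invariants of a global skew-hermitian space satisfy one product relation, which we can meet by the choice at $p$. So there is a global $W$ of signature $(1,\ell+1)$, unramified outside $S$, with $Z_v^*$ non-zero on $R(W_v)$ for all finite $v\in S$.

At infinity, $Z_\infty(s_0)$ for the vectors $\varphi_P$ is the convergent integral (7). Thus the local lifts are non-zero at all $v\in S$. They are non-zero outside $S$ by the unramified correspondence, since $\dim W>\dim V$. By Lemma 3.1, (d) applies.

By Lemmas 3.3 and 4.1, we can choose data for which (8) has order at most 0 at $s_0$. Since it is holomorphic there, its value is non-zero.

Now let $0\neq F\in S_\ell(K)$ generate a copy of $\pi$. We have shown that $\theta^*(F',\phi)\ne0$ for some $G(\mathbb A_f)$-translate $F'$ of $F$ and some $\phi$. Move the translation to $\phi$ and average over $K$. We may then assume that $F'=F$ and that $\phi$ is $K$-invariant. With $f=\overline{\theta^*(F,\phi)}$ and $P\neq0$,
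$$\int_{[G]}\theta_\mu(f,\phi)_P\,\overline{F_P}\,dg=\|P\|^2\|f\|^2>0.$$
So the orthogonal complement of $S_\ell^\theta(K)$, which is Hecke-stable, contains no copy of $\pi_f^K$. This proves B(2). ∎

## 5. Theta classes on CM abelian varieties

Let $U$ be skew-hermitian, possibly degenerate. For an $\mathcal O_E$-lattice $\Lambda$ with $\operatorname{Re}\langle\Lambda,\Lambda\rangle\subset\mathbb Z$, put $A_\Lambda=U_{\mathbb R}/\Lambda$. This is a product of CM elliptic curves. Let $L_\Lambda$ be the Appell–Humbert line bundle with hermitian form $2\{\,,\}$ and trivial semicharacter, rigidified at $0$.

Let $C(U)$ be the space of smooth functions on $[\mathcal H(U)]$ with central character $\psi$. The map $\Phi\mapsto e^{\pi\{x,x\}}\Phi(x,0)$, for $x\in U_{\mathbb R}$, identifies $C(U)$ with the union of the spaces of smooth sections of the $L_\Lambda$. Hence
$$\mathbf H^q(U):=\varinjlim_\Lambda H^q(A_\Lambda,L_\Lambda)$$
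is computed by the Dolbeault complex $C(U)\otimes\bigwedge^\bullet\overline{U_{\mathbb R}}^{\,*}$. These groups carry:

- pullbacks along form-preserving $E$-linear maps;
- cup products, under which the forms add;
- an action $\rho$ of $\mathcal H(U)(\mathbb A_f)$ by right translation.

We write $\rho(x)=\rho(x,0)$ and $\Phi(x)=\Phi(x,0)$. By density, $\Phi$ is determined by its values on $U(\mathbb A_f)$.

The action $\rho$ has an algebraic description, due to Mumford [Mu]. View $x\in U(\mathbb A_f)$ as an element of the rational Tate module, and take $\Lambda$ small. Let $\gamma$ be any automorphism of $L_\Lambda$ covering the same torsion translation as $\rho(x/2)$. Let $\epsilon$ be the lift of $-1$ that is the identity on the fibre at $0$. The group law gives
$$\rho(x)=\gamma\epsilon\gamma^{-1}\epsilon.\tag{9}$$
In particular, the values $\Phi(x)=(\rho(x)\Phi)(0)$ of a holomorphic section are defined algebraically.

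**Lemma 5.1.** *Let $\sigma\in\operatorname{Aut}(\mathbb C/\mathbb Q^{ab})$. There exist $s\in E^1(\mathbb A_f)$ and $\sigma$-linear automorphisms $\sigma_*$ of all the $\mathbf H^q(U)$, compatible with pullbacks and cup products, such that for $x\in U(\mathbb A_f)$ and $\Phi\in\mathbf H^0(U)$,*
$$\sigma_*\rho(x)=\rho(sx)\sigma_*,\qquad(\sigma_*\Phi)(sx)=\sigma(\Phi(x)).$$

*Proof.* The main theorem of complex multiplication [S1, Theorem 5.4] gives a finite idele $s$ and isomorphisms $A_\Lambda^\sigma\cong A_{s\Lambda}$ under which $\sigma$ acts on torsion points by $s$. This property determines the isomorphisms, so they commute with $E$-linear maps.

Since $\sigma$ fixes $\mathbb Q^{ab}$, the idele $s\bar s$ is a positive rational number. It is everywhere a local norm, hence a global norm. After scaling by $E^\times$ we may assume $s\bar s=1$.

The bundles $L_\Lambda^\sigma$ and $L_{s\Lambda}$ have the same Weil pairing, because $\sigma$ fixes the roots of unity. Both are squares of symmetric bundles, so both have trivial semicharacter. They are therefore uniquely isomorphic as rigidified bundles. This defines $\sigma_*$. Uniqueness gives the compatibilities, and (9) gives the two formulas. ∎

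Now put $U_0=V_0\otimes W_0$, and write $\rho_0,\omega_0,\theta_0$ for the associated objects. The space $U_0$ has exactly $\ell$ negative directions. The map $\xi\mapsto\theta_0(\rho_0(\cdot)\xi)$ identifies $\rho_{0,\infty}\otimes\rho_{0,f}$ with $C(U_0)$.

The complex $\rho_{0,\infty}\otimes\bigwedge^\bullet\overline{U_{0,\mathbb R}}^{\,*}$ is the completed tensor product of the complexes $B_p:\mathcal S(\mathbb R)\to\mathcal S(\mathbb R)$. In a positive direction, $B_p$ is surjective and its kernel is spanned by the vacuum. In a negative direction, it is injective and its cokernel is spanned by the vacuum. These complexes split continuously.

So the cohomology is one-dimensional and lies in degree $\ell$. For any decomposition into definite subspaces, it is spanned by the vacuum tensored with the top antiholomorphic form on the negative subspace. Fix a generator $\mathbf c$. We obtain a Heisenberg-equivariant isomorphism
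$$\Theta:\rho_{0,f}\xrightarrow{\ \sim\ }\mathbf H^\ell(U_0),\qquad\xi\mapsto\mathbf c\otimes\xi.$$
The group $\mathrm U(U_0)(\mathbb R)$ acts on $\mathbf c$ by a character. On a maximal compact subgroup this character is ${\det}_{U^-}^{-1}{\det}_{U^-}=1$, so it is trivial.

Fix a non-zero constant $(0,\ell)$-form $d\bar y$ on $W_{0,\mathbb R}$. Define
$$\operatorname{Tr}:\mathbf H^\ell(W_0(0))\xrightarrow{\ \sim\ }\mathbb C,\qquad \Phi\,d\bar y\mapsto\int_{[W_0]}\Phi.$$

For a positive vector $v\in V_{0,\mathbb R}$, put $\iota_v(y)=v\otimes y$. Consider the decomposition with negative part $v\otimes W_{0,\mathbb R}$. Let $\eta_v$ be the top antiholomorphic form on this part with $\iota_v^*\eta_v=d\bar y$. Let $\xi_v$ be the multiple of the vacuum for which $\xi_v\otimes\eta_v$ represents $\mathbf c$.

Invariance of $\mathbf c$ gives $\omega_0(g_0)\xi_v=\xi_{g_0v}$ for $g_0\in\mathrm U(V_0)(\mathbb R)$. Also $\xi_{zv}=\bar z^\ell\xi_v$ for $z\in\mathbb C^\times$. Thus the functionals $\lambda_v(\xi)=\langle\xi,\xi_v\rangle/\|\xi_v\|^2$ satisfy
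$$\lambda_v\circ\omega_0(g_0)=\lambda_{g_0^{-1}v},\qquad\lambda_v=\bar z^{\ell}\lambda_{zv}.\tag{10}$$

## 6. Arithmetic of Fourier–Jacobi coefficients

Let $f\in\mathcal S_\kappa(W)$ and $h\in H(\mathbb A_f)$. Expanding $\mathbf f(\tau e+y+e^*,h)$ in powers of $q=e^{2\pi i\tau}$ gives, for real $a>0$,
$$f\big(u(y,r)\,m_H(a,1)\,h\big)=a^\kappa\sum_{t>0}e^{-2\pi ta^2}\,\psi(tr)\,f_t(h)(y),\qquad f_t(h)\in\mathbf H^0(W_0(-t)).\tag{11}$$
For fixed $h$, only $t$ in some lattice $t_0\mathbb Z$ occur. The $f_t(h)$ are then sections of the powers $L^{t/t_0}$ of one bundle $L$ on one abelian variety $A_{\Lambda_0}$, with $\Lambda_0\subset W_0$.

Over a large enough number field $k$, a CM abelian variety extends to an abelian scheme over $\mathcal O_k$ [ST]. Homomorphisms and rigidified line bundles extend uniquely. We call a cohomology class **integral over $k$** if it comes from this model.

The arithmetic theory of these coefficients goes back to Shimura [S2]. We prove the exact statement that we need.

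**Proposition 6.1.**

1. *Let $\sigma$ and $s$ be as in Lemma 5.1, and put $\mathbf s=m_H(1,s\cdot\mathrm{id})$. For each $f\in\mathcal S_\kappa(W)$ there is $f^\sigma\in\mathcal S_\kappa(W)$ with $f^\sigma_t(\mathbf sh)=\sigma_*f_t(h)$ for all $t$ and $h$.*
2. *The space $\mathcal S_\kappa(W)$ is spanned by forms $f$ with the following property. For each $h$ there are a number field $k$ and an integer $D\geq1$ such that $Df_t(h)$ is integral over $k$ for all $t$.*

*Proof.* Fix a lattice $\Lambda_W\subset W$ and a principal congruence subgroup $K'$ of level at least 3. Let $\tilde K'$ be the corresponding subgroup of the similitude group.

For a positive line $\mathfrak l\subset W_{\mathbb R}$, give $W_{\mathbb R}$ the complex structure $-i$ on $\mathfrak l$ and $i$ on $\mathfrak l^\perp$. Then $B_{\mathfrak l,h}=W_{\mathbb R}/h\Lambda_W$ is a polarised abelian variety with $\mathcal O_E$-action and level structure $h$. This identifies
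$$X=H(\mathbb Q)\backslash\{\mathfrak l\}\times H(\mathbb A_f)/K'$$
with an open and closed part of the fine PEL moduli scheme of level $\tilde K'$ [Ko, §§5, 8]. By the Hasse principle for hermitian forms, it is the part where the level structure respects the Weil pairing for the standard roots of unity. So $X$ is defined over $\mathbb Q^{ab}$.

The lines $\mathfrak l$ form an algebraic subbundle of $H_1^{dR}(B)$, and forms of weight $\kappa$ are the sections of $\mathfrak l^\kappa$. Since $\dim X\ge2$, holomorphic sections are algebraic by the Koecher principle. Let $f^\sigma$ be the $\sigma$-conjugate section.

For $\mathfrak l=\mathbb C(\tau e+e^*)$, the variety $B_{\mathfrak l,h}$ is isogenous to
$$B'=(C_\tau\otimes\mathcal O_E)\times A_{\Lambda_0},\qquad C_\tau=\mathbb C/(\mathbb Z+\mathbb Z\tau).$$
Take the product level structure on $B'$ and compose it with $h$. This defines a morphism $j_h:Y(m)\to X$ from a connected modular curve, and $j_h^*\mathfrak l$ is the Hodge bundle. After scaling the identification of forms with sections by one fixed constant, the $q$-expansion of $j_h^*f$ is $\sum_tf_t(h)(0)q^t$. Note also that
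$$f_t(u(y,0)h)(0)=f_t(h)(y)\qquad(y\in W_0(\mathbb A_f)).$$

*Proof of (1).* Conjugation by $\sigma$ changes the level structure on $A_{\Lambda_0}$, up to isogeny, by $s$. Hence $j_h^\sigma=j_{\mathbf sh}$. The $q$-expansion principle on $Y(m)$ gives
$$f_t^\sigma(\mathbf sh)(0)=\sigma(f_t(h)(0)).$$
The case $t=0$ shows that $f^\sigma$ is cuspidal. Replace $h$ by $u(y,0)h$ and use $\mathbf su(y,0)=u(sy,0)\mathbf s$. This gives $f^\sigma_t(\mathbf sh)(sy)=\sigma(f_t(h)(y))$ for all $y\in W_0(\mathbb A_f)$. Lemma 5.1 now proves (1).

*Proof of (2).* By (1), the cusp forms are spanned by sections defined over number fields. Fix such an $f$, and fix $h$.

*Step 1: a common field of definition.* Choose $k\supset E$ over which $X$, $f$, $A_{\Lambda_0}$, its endomorphisms and $L$ are defined. An element $\sigma\in\operatorname{Aut}(\mathbb C/k)$ acts on the Tate module of $A_{\Lambda_0}$ by a scalar $s$, and $s\bar s$ is the cyclotomic character.

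Take $C_\tau$ to be the Tate curve. Then $\sigma$, acting on coefficients of $q$-series, changes the product level structure on $B'$ by $d=\mathrm{diag}(s\bar s,s,1)$. Enlarge $k$ so that $d\in h\tilde K'h^{-1}$ for every $\sigma$. Since $d\,u(y,0)=u(sy,0)\,d$, we get
$$\sigma(f_t(h)(y))=f_t(h)(sy).$$
By (9), this says that the section $f_t(h)$ is fixed by $\sigma$. So all $f_t(h)$ are defined over $k$.

*Step 2: values at points of good reduction.* The map from $X$ to the moduli stack of polarised abelian varieties, in characteristic zero, is finite. Cover that stack over $\mathbb Z$ by finitely many affine étale charts $\operatorname{Spec}R$ on which $H_1^{dR}$ is free.

The coordinates of $f$ in $(H_1^{dR})^{\otimes\kappa}$ are integral over $R\otimes\mathbb Q$. So for some integer $D_0\geq 1$, those of $D_0f$ are integral over $R$. Consequently, for every finite place $\mathfrak P$ of $\overline{\mathbb Q}$, the value of $D_0f$ is $\mathfrak P$-integral at each point with good reduction at $\mathfrak P$.

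*Step 3: $q$-expansions.* Choose $D_1\geq1$ with $D_1h\Lambda_W\subset\mathcal O_Ee+\Lambda_0+\mathcal O_Ee^*$, and put $D=D_0D_1^\kappa$. Let $\mathfrak P$ lie over $p$, and let $y\in W_0(\mathbb A_f)$ have $y_p=0$.

Then $D_1$ times the quasi-isogeny $B_{\mathfrak l,u(y,0)h}\to B'$ is $p$-integral. So the elliptic modular form $\mathsf g=D\,j_{u(y,0)h}^*f$ is $\mathfrak P$-integral at every elliptic curve with good reduction at $\mathfrak P$.

Consider the characteristic polynomial of $\mathsf g^{12}/\Delta^\kappa$ over $\overline{\mathbb Q}[j]$. Its coefficients are polynomials in $j$ that take $\mathfrak P$-integral values at all $\mathfrak P$-integral $j$. The residue field is infinite, so these polynomials have $\mathfrak P$-integral coefficients.

The $q$-expansion of $\mathsf g$ has bounded denominators, as for any congruence cusp form over $\overline{\mathbb Q}$ [S1, Theorem 3.52]. Its Gauss norm at $\mathfrak P$ is therefore finite. That norm is multiplicative, so the monic equation forces it to be at most 1. Thus $Df_t(h)(y)$ is $\mathfrak P$-integral for all $t$ and all $y$ with $y_p=0$.

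*Step 4: from values to sections.* In (9) we may scale $\gamma$ so that it preserves the model at $\mathfrak P$. So $\rho(y)$ preserves that model. Step 3 therefore says that $Df_t(h)$ is $\mathfrak P$-integral at every prime-to-$p$ torsion point. These points are Zariski dense in the special fibre. A non-integral section could be rescaled to have a non-zero reduction vanishing at all of them, which is impossible. Hence $Df_t(h)$ is integral at every $\mathfrak P$. ∎

## 7. The Fourier coefficients of a lift

Put $Y=b\otimes W+V_0\otimes e$. It is isotropic, stable under both parabolic subgroups, and $Y^\perp/Y=U_0$. For $\Phi\in\omega$, define the $\omega_0$-valued Schwartz functions
$$\Phi(w,v)=\mathrm{ev}_Y\big(\rho(b^*\otimes w-v\otimes e^*)\Phi\big),\qquad\Phi[\alpha,v]=\Phi(\bar\alpha e,v).$$
The same notation applies to the finite and archimedean parts. Formula (5) and the Heisenberg group law give
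$$(\omega(n(0,\zeta))\Phi)(w,v)=\psi(\zeta\langle w,w\rangle)\,\Phi(w,v),\tag{12}$$
$$(\omega(n(x,\zeta))\Phi)[\alpha,v]=\psi_{\alpha v}(n(x,\zeta))\,\Phi[\alpha,v],\tag{13}$$
$$(\omega(u(y,r))\Phi)[\alpha,v]=\rho_0\big(v\otimes y,-(v,v)r\big)\,\Phi[\alpha,v],\tag{14}$$
$$\big(\omega(m_G(z,g_0),m_H(a,k))\Phi\big)[\alpha,v]=\delta\cdot\omega_0(g_0\otimes k)\,\Phi[z\bar a^{-1}\alpha,\ \bar ag_0^{-1}v].\tag{15}$$
Here $\delta$ is an automorphic character of the product of the two Levi subgroups. The determinant on $Y$ is $z^{\ell+2}a^n(a/\bar a)\det g_0\det k$, so
$$\delta_\infty=\bar z^{\ell}|z|^2\,a\bar a^{\,n-1}\det k.\tag{16}$$

Let $K'\subset H(\mathbb A_f)$ be a neat compact open subgroup fixing $f$ and $\phi$. Let $h_1,\dots,h_r$ represent $P_H(\mathbb Q)\backslash H(\mathbb A_f)/K'$. By neatness, $\Gamma_j=P_H(\mathbb Q)\cap h_jK'h_j^{-1}$ lies in $N_H(\mathbb Q)$. Put
$$c_j=\operatorname{vol}(K')\operatorname{vol}(\Gamma_j\backslash N_H(\mathbb R)).$$
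We normalise the measures so that these numbers are rational.

**Theorem 7.1.** *There is a constant $C$, independent of $\mu,f,\phi,T$ and $g$, such that*
$$a_{\theta_\mu(f,\phi)}(T,g)=C\sum_{j}c_j\sum_{\substack{\alpha\in E^\times,\ v\in V_0\\ \alpha v=T}}\alpha^\ell\,\operatorname{Tr}\Big(\iota_v^*\,\Theta\big(\phi_j[\alpha,v]\big)\cup f_{(v,v)}(h_j)\Big),\tag{17}$$
*where $\phi_j=\omega(g,h_j)\phi$. The sum is finite.*

*Proof.* The support of $\phi_j$ confines $\alpha$ and $v$ to lattices. Hence $(v,v)$ is bounded below, $|\alpha|$ is bounded above, and the sum is finite.

*Step 1: unfolding.* We have
$$\theta(\Phi)=\sum_{w\in W}\theta^{(w)}(\Phi),\qquad\theta^{(w)}(\Phi)=\sum_{v\in V_0}\theta_0(\Phi(w,v)).$$
The term $\theta^{(w)}(\Phi)$ is the theta functional of $V_0\otimes W$ applied to $\mathrm{ev}_{b\otimes W}(\rho(b^*\otimes w)\Phi)$. So $\theta^{(\gamma^{-1}w)}=\theta^{(w)}\circ\omega(\gamma)$ for $\gamma\in H(\mathbb Q)$.

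By (12), only isotropic $w$ contribute to the $\psi_T$-coefficient. The term $w=0$ is $N_G$-invariant and contributes nothing. By Witt's theorem and (13), the $\psi_T$-coefficient of $\theta(\Phi)$ is
$$\sum_{\gamma\in P_H(\mathbb Q)\backslash H(\mathbb Q)}\ \sum_{\alpha v=T}\theta_0\big((\omega(\gamma)\Phi)[\alpha,v]\big).$$
The absolute series has moderate growth on $H$, and $f$ decays rapidly, so we may unfold. The $\psi_T$-coefficient of $\theta_\mu(f,\phi)_P$ at $gg_\infty$ becomes
$$\operatorname{vol}(K')\sum_j\sum_{\alpha v=T}\int_{\Gamma_j\backslash H(\mathbb R)}\theta_0\big((\omega(g_\infty,h)\varphi_P)[\alpha,v]\otimes\phi_j[\alpha,v]\big)\,f(hh_j)\,dh.$$
The integrand is right $K'_\infty$-invariant. Write $h=u\,m_H(a,1)$ with $a>0$, so that the measure is $a^{-2\ell-2}\,du\,d^\times a$.

*Step 2: the unipotent integral.* Put $t=(v,v)$. By (11) and (14), integration over $u$ produces the continuous functional
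$$\mathcal B(\xi)=\int_{[W_0]}\theta_0\big(\rho_0(v\otimes y)(\xi\otimes\phi_j[\alpha,v])\big)\,f_t(h_j)(y)\,dy$$
on $\rho_{0,\infty}$, evaluated at $\xi=(\omega(g_\infty)\varphi_P)[\alpha/a,av]$.

Use the Fock model whose negative part is $v\otimes W_{0,\mathbb R}$. Since $f_t(h_j)$ is holomorphic, integration by parts shows that $\mathcal B$ kills the images of the antiholomorphic derivatives along this part. These derivatives are multiples of the operators of multiplication by $z'_p$. So $\mathcal B$ sees only monomials in the positive variables.

A scalar $c\in\mathrm U(W_0)(\mathbb R)$ acts on such a monomial of degree $d$ by $c^{d-\ell}$. On the other hand, $\mathrm U(W_0)(\mathbb R)$ fixes $\varphi_P$, so (15) and (16) show that $c$ acts on our vector $\xi$ by $c^{-\ell}$. Only $d=0$ survives. Therefore
$$\mathcal B(\xi)=\lambda_v(\xi)\,\mathcal B(\xi_v)=\lambda_v(\xi)\operatorname{Tr}\big(\iota_v^*\Theta(\phi_j[\alpha,v])\cup f_t(h_j)\big).$$

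*Step 3: the archimedean integral.* The powers of $a$ cancel, since $n+\kappa-2\ell-2=0$. What remains is
$$I_{\alpha,v}(g_\infty)_P=\int_0^\infty\lambda_v\big((\omega(g_\infty)\varphi_P)[\alpha/a,av]\big)\,e^{-2\pi(v,v)a^2}\,d^\times a.$$
This converges for all $\alpha\in\mathbb C^\times$ and all positive $v\in V_{0,\mathbb R}$. We claim that
$$I_{\alpha,v}=\alpha^\ell I_{1,\alpha v}.\tag{18}$$
It suffices to prove $I_{c\alpha,v}=c^\ell I_{\alpha,cv}$ for $c>0$ and for $|c|=1$.

For $c>0$, substitute $a\mapsto ca$ and use (10). For $|c|=1$, the element $m_H(\bar c,1)\in K'_\infty$ acts on $\Phi=\omega(g_\infty)\varphi_P$ by $\bar c^{\,\kappa}$. Comparison with (15) gives $\Phi[c\alpha,v]=c^{2\ell}\Phi[\alpha,cv]$, and (10) contributes $\bar c^{\,\ell}$. This proves (18).

Hence the $\psi_T$-coefficient of the lift is $I_{1,T}(g_\infty)$ times the double sum in (17). By (10), (15), (16) and (18),
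$$I_{1,T}(m_G(z,g_0)g_\infty)=\bar z^\ell|z|^2\,I_{z,g_0^{-1}T}(g_\infty)=|z|^{2\ell+2}\,I_{1,zg_0^{-1}T}(g_\infty).$$
This is the transformation law (4).

If the double sum always vanishes, there is nothing more to prove. Otherwise Lemma 3.1 and (3) give $I_{1,T}=C\,\mathcal W_T$ for one $T$. The real Levi subgroup acts transitively on positive vectors, so the same $C$ works for every $T$. ∎

## 8. Proof of Theorem B(1) and Corollary C

**Proposition 8.1.** *For $F\in S_\ell^\theta(K)$ and $g\in G(\mathbb A_f)$, the numbers $a_F(T,g)$ generate a finitely generated abelian group.*

*Proof.* By linearity, we may take $F=\theta_\mu(f,\phi)$ with $f$ as in Proposition 6.1(2), and consider a single $j$ in (17).

The function $\phi_j$ is locally constant with compact support. So, as $T$ varies, $\alpha$ stays in a fractional ideal, $v$ stays in a lattice $\Lambda_V$, and $\phi_j[\alpha,v]$ takes finitely many values. Their images under $\Theta$ come from a single group $H^\ell(A_\Lambda,L_\Lambda)$.

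Shrink $\Lambda_0$ so that $\Lambda_V\otimes\Lambda_0\subset\Lambda$. Each $\iota_v$ is then a homomorphism $A_{\Lambda_0}\to A_\Lambda$. Choose a number field $k$ over which both varieties, their bundles and all homomorphisms between them are defined, with good reduction everywhere. Enlarge $k$ so that all $Df_t(h_j)$ are integral over $k$.

Our finitely many theta classes are complex linear combinations of finitely many integral classes $\Theta_i$. Each product $\iota_v^*\Theta_i\cup Df_{(v,v)}(h_j)$ lies in $H^\ell(\mathcal A,\mathcal O_{\mathcal A})$, where $\mathcal A/\mathcal O_k$ is the abelian scheme extending $A_{\Lambda_0}$. This is a finitely generated abelian group independent of $v$. The proposition follows from (17). ∎

**Proposition 8.2.** *The space of functions $\mathcal R=\{a_F:F\in S_\ell^\theta(K)\}$ is stable under $\operatorname{Aut}(\mathbb C/\mathbb Q^{ab})$, acting on values.*

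*Proof.* Fix $\sigma$, let $s$ be as in Lemma 5.1, and let $\theta_\mu(f,\phi)$ be one of the lifts spanning $S^\theta_\ell(K)$.

Realise $\rho_{0,f}$ in a Schrödinger model for a rational polarisation, and write $\xi^\sigma=\sigma\circ\xi$. Define $\phi^\sigma$ by $\phi^\sigma(w,v)=\phi(w,v)^\sigma$. These operations commute with the Heisenberg groups, because $\sigma$ fixes the values of $\psi_f$.

By Schur's lemma, conjugating $\omega_{\mu,f}$ by $\phi\mapsto\phi^\sigma$ multiplies it by a smooth character of $G(\mathbb A_f)\times H(\mathbb A_f)$. This character factors through the two determinants, since the local special unitary groups are isotropic and hence perfect.

On the elements $(m_G(z,1),m_H(a,1))$, the character equals $\sigma(\delta_f)/\delta_f$ by (15). For $z,a\in E^\times$ we have $\delta_f=\delta_\infty^{-1}\in E$, so its value is 1. By Hilbert's Theorem 90, it is trivial on rational points. The conjugated representation is therefore $\omega_{\mu',f}$ for a pair $\mu'$ with the same archimedean components as $\mu$.

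On units, the new character $\nu'$ equals $\sigma\circ\nu$, so $\mu'$ is admissible. Moreover
$$(\omega_\mu(g,h)\phi)^\sigma=\omega_{\mu'}(g,h)\phi^\sigma,$$
so $\phi^\sigma$ is invariant under $K\times K'$.

Write $\doteq$ for equality up to a non-zero factor independent of $T,g,j,\alpha,v$ and $\xi$. By Lemma 5.1, the maps $\xi\mapsto\sigma_*\Theta(\xi)$ and $\xi\mapsto\Theta(\omega_0(s)\xi^\sigma)$ are $\sigma$-linear bijections that carry $\rho_0(x)$ to $\rho(sx)$. Schur's lemma gives
$$\sigma_*\Theta(\xi)\doteq\Theta(\omega_0(s)\xi^\sigma).$$
Also $\sigma\circ\operatorname{Tr}\doteq\operatorname{Tr}\circ\,\sigma_*$, since the source of $\operatorname{Tr}$ is one-dimensional. By (15),
$$\omega_0(s)\big(\phi_j[\alpha,v]\big)^\sigma\doteq\phi'_j[\alpha,v],\qquad\text{where }\phi'_j=\omega_{\mu'}(g,\mathbf sh_j)\phi^\sigma.$$
Combining these facts with Proposition 6.1(1), and putting $t=(v,v)$, we obtain
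$$\sigma\Big(\operatorname{Tr}\big(\iota_v^*\Theta(\phi_j[\alpha,v])\cup f_t(h_j)\big)\Big)\doteq\operatorname{Tr}\big(\iota_v^*\Theta(\phi'_j[\alpha,v])\cup f^\sigma_t(\mathbf sh_j)\big).$$

By strong approximation for $N_H$, the $h_j$ also represent $P_H(\mathbb Q)N_H(\mathbb A_f)\backslash H(\mathbb A_f)/K'$. The element $\mathbf s$ is central in the Levi subgroup, and conjugation by it preserves Haar measure on $N_H(\mathbb A_f)$. So the $\mathbf sh_j$ form another set of representatives, with the same numbers $c_j$.

Finally, $\sigma$ fixes $c_j\alpha^\ell\in E$. Applying $\sigma$ to (17) therefore gives
$$\sigma\circ a_{\theta_\mu(f,\phi)}\doteq a_{\theta_{\mu'}(f^\sigma,\phi^\sigma)}\in\mathcal R.\qquad∎$$

**Proof of Theorem B(1).** The space $\mathcal R$ is finite-dimensional. Choose pairs $(T_1,g_1),\dots,(T_d,g_d)$ such that evaluation at them is an isomorphism $\mathcal R\to\mathbb C^d$. Let $a_1,\dots,a_d\in\mathcal R$ correspond to the standard basis.

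By Proposition 8.2, $\sigma\circ a_i=a_i$ for every $\sigma\in\operatorname{Aut}(\mathbb C/\mathbb Q^{ab})$. So each $a_i$ takes values in $\mathbb Q^{ab}$. By Proposition 8.1, for fixed $g$ its values generate a finitely generated subgroup of $\mathbb Q^{ab}$. Such a subgroup lies in some $D^{-1}\mathbb Z[e^{2\pi i/m}]$.

Lift the $a_i$ to $S_\ell^\theta(K)$ and add a basis of the kernel of $F\mapsto a_F$. The result is a basis of arithmetic forms. This completes the proofs of Theorems B and A. ∎

**Proof of Corollary C.** The $\mathbb Q$-valued Hecke operators act on $\mathcal R$ by convolution in $g$, so they preserve its $\mathbb Q^{ab}$-structure. Each eigenspace in $\mathcal R$ therefore has a basis with values in $L\mathbb Q^{ab}=L(\mu_\infty)$. The unramified Hecke algebra acts semisimply on cusp forms, so each eigenspace in $S_\ell^\theta(K)$ maps onto the corresponding eigenspace in $\mathcal R$. Lift a basis as above. The eigenvalues are algebraic because the representations are cohomological. ∎

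## References

- [GQT] W. T. Gan, Y. Qiu, S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. 198 (2014).
- [GR] S. Gelbart, J. Rogawski, *L-functions and Fourier–Jacobi coefficients for the unitary group U(3)*, Invent. Math. 105 (1991).
- [GW] B. Gross, N. Wallach, *On quaternionic discrete series representations, and their continuations*, J. reine angew. Math. 481 (1996).
- [HKS] M. Harris, S. Kudla, W. Sweet, *Theta dichotomy for unitary groups*, J. Amer. Math. Soc. 9 (1996).
- [HMY] A. Hilado, F. McGlade, P. Yan, *Fourier coefficients and algebraic cusp forms on U(2,n)*, arXiv:2404.17743.
- [JS] H. Jacquet, J. Shalika, *A non-vanishing theorem for zeta functions of GL(n)*, Invent. Math. 38 (1976); *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).
- [Ko] R. Kottwitz, *Points on some Shimura varieties over finite fields*, J. Amer. Math. Soc. 5 (1992).
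- [KS] H. Kim, Y. Shan, *Rationality of quaternionic Eisenstein series on U(2,n)*, arXiv:2601.21223.
- [Ku] S. Kudla, *Splitting metaplectic covers of dual reductive pairs*, Israel J. Math. 87 (1994).
- [KuS] S. Kudla, W. Sweet, *Degenerate principal series representations for U(n,n)*, Israel J. Math. 98 (1997).
- [L1] J.-S. Li, *Theta lifting for unitary representations with non-zero cohomology*, Duke Math. J. 61 (1990).
- [L2] J.-S. Li, *Non-vanishing theorems for the cohomology of certain arithmetic quotients*, J. reine angew. Math. 428 (1992).
- [LR] E. Lapid, S. Rallis, *On the local factors of representations of classical groups*, in Automorphic Representations, L-functions and Applications, de Gruyter, 2005.
- [LS] J.-P. Labesse, J. Schwermer, *Central morphisms and cuspidal automorphic representations*, J. Number Theory 205 (2019).
- [Mu] D. Mumford, with M. Nori and P. Norman, *Tata Lectures on Theta III*, Birkhäuser, 1991.
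- [MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291, 1987.
- [P1] A. Pollack, *Exceptional theta functions and arithmeticity of modular forms on G₂*, arXiv:2211.05280.
- [P2] A. Pollack, *Automatic convergence and arithmeticity of modular forms on exceptional groups*, arXiv:2408.09519.
- [Ra] S. Rallis, *On the Howe duality conjecture*, Compositio Math. 51 (1984).
- [S1] G. Shimura, *Introduction to the Arithmetic Theory of Automorphic Functions*, Princeton, 1971.
- [S2] G. Shimura, *The arithmetic of automorphic forms with respect to a unitary group*, Ann. of Math. 107 (1978).
- [Sn] S. W. Shin, *On the cohomological base change for unitary similitude groups*, appendix to a paper of W. Goldring, Compositio Math. 150 (2014).
- [ST] J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).
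- [Wu] C. Wu, *Irreducibility of theta lifting for unitary groups*, J. Number Theory 133 (2013).
- [Ya] T. Yang, *Theta functions and Hecke L-functions*, J. reine angew. Math. 485 (1997).
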